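# Euclidean TSP is Hard to Approximate in Dimension O(log n / log log n): A Lower Bound Framework for Growing Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For fixed accuracy, Arora's schemes for Euclidean TSP and Steiner tree [J. ACM'98] run in time $2^{d^{O(d)}}\mathrm{poly}(n)$. The known hardness results, starting with Trevisan [STOC'97], exclude only $2^{2^{o(d)}}\mathrm{poly}(n)$. We close this gap. Both problems, as well as $k$-means and independent set of unit balls, are NP-hard to approximate within a constant factor in dimension $(2+o(1))\log n/\log\log n$, under randomized reductions. Hence the exponent $d^{\Theta(d)}$ is necessary unless NP has randomized subexponential algorithms. For TSP we also give an algorithm showing that, under the Satisfiability Hypothesis, the exponent $(\sqrt d/\varepsilon)^{d(1\pm o(1))}$ is the right one up to factors $n^{o(1)}$. Our framework combines the blocks of wires of Cáceres, Kisfaludi-Bak and Odak with a new wiring theorem that tolerates faults in a constant fraction of the grid.

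## 1 Introduction

Geometric approximation schemes pay heavily for the dimension. Arora's schemes for TSP and Steiner tree in $\mathbb R^d$ [Aro98] have running time $n(\log n)^{(O(\sqrt d/\varepsilon))^{d-1}}$, which is $2^{d^{O(d)}}\mathrm{poly}(n)$ for fixed $\varepsilon$. The same exponent appears in the $n^{d^{O(d)}}$ running times of shifting for independent set of unit balls [HM85] and of local search for $k$-means [FRS19].

For fixed $d$, the dependence on $\varepsilon$ has been studied closely. Matching or nearly matching lower bounds were derived from Gap-ETH for TSP [KNW25], clustering [CKSS26] and problems solved by shifting [CKO26]. These bounds treat $d$ as a constant. Moreover, recent preprints claim to refute ETH, and with it Gap-ETH [Ope26, Cla26]. We use neither hypothesis.

For growing $d$, the best lower bound goes back to Trevisan [Tre00]. He proved that Euclidean TSP is APX-hard in dimension $O(\log n)$, which excludes time $2^{2^{o(d)}}\mathrm{poly}(n)$ unless NP has subexponential algorithms. The same dimension was reached for $k$-means [ACKS15] and, very recently, for Steiner tree by Bartlmae [Bar26]. Bartlmae also points out the gap that remains: Arora's scheme is a PTAS up to dimension about $\log\log n/\log\log\log n$, while hardness begins at dimension $O(\log\log n)$.

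**Question 1.** *For fixed $\varepsilon$, is the exponent $d^{\Theta(d)}$ necessary, or does $2^{O(d)}$ suffice?*

A natural starting point is the framework of Cáceres, Kisfaludi-Bak and Odak [CKO26]. They draw the incidence graph of a formula in a grid using cube wiring [BBKMZ20], and they divide the grid into blocks. Each block becomes one CSP variable that records all wires passing through it. The analysis then bounds the number of wires that a violated constraint can corrupt.

Used directly, this does not go below logarithmic dimension. For $N$ wires the grid has side about $N^{1/(d-1)}$, and a single hyperplane cuts all of them. A constant gap therefore forces $d=\Omega(\log N)$. No better drawing can protect most wires either, since every bounded-degree graph with short edges on well-separated points in dimension $o(\log N)$ has sparse balanced cuts.

### 1.1 Our contribution

We answer Question 1 by showing that $d^{\Theta(d)}$ is necessary. Write
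$$Q=(\sqrt d/\varepsilon)^d .$$

**Theorem 1 (Main theorem).** *There is $\varepsilon_0>0$ such that the following holds for each of Euclidean TSP, Euclidean Steiner Tree, Euclidean $k$-Means and Maximum Independent Set of unit balls. Let $d$ be sufficiently large and let $2^{-d^{1/4}}\le\varepsilon\le\varepsilon_0$. There are a number $\nu=Q^{1-o(1)}$ and a randomized $\mathrm{poly}(Q)$-time reduction that maps every 3-CNF formula $\phi$ of size at most $\nu$ to a threshold and an instance in $\mathbb R^d$ with $n$ points, $\nu\le n\le Q$, such that*

1. *if $\phi$ is satisfiable, the optimum is at least as good as the threshold, and*
2. *otherwise, with probability at least $2/3$, the optimum is worse than the threshold by a factor greater than $1+\varepsilon$.*

*The term $o(1)$ tends to $0$ as $d\to\infty$, uniformly in $\varepsilon$.*

**Corollary 2 (Applications).** *Each of the four problems has the following properties.*

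1. *Approximation within $1+\varepsilon_0$ in dimension $(2+o(1))\log n/\log\log n$ is NP-hard under randomized reductions.*
2. *Suppose that, for some $\gamma>0$, 3-SAT of size $N$ has no randomized $2^{N^\gamma}$-time algorithm. Then for some $c>0$ no $(1+\varepsilon_0)$-approximation runs in time $n^{d^{cd}}$. Also, for some $C$, there is no PTAS in dimension $C\log\log n/\log\log\log n$.*
3. *Fix $\beta\ge0$ and $0<\eta<1$, and let $\varepsilon=\varepsilon_0d^{-\beta}$. Under the randomized Satisfiability Hypothesis, no $(1+\varepsilon)$-approximation runs in time $2^{Q^{1-\eta}n^{\eta/2}}$.*

The algorithms cited above show that parts 1 and 2 are tight, up to constant factors in the dimension and the value of $c$. For TSP, the next theorem shows that the power of $Q$ in part 3 is tight as well.

**Theorem 3.** *For every $\eta>0$ there is $C$ such that, for all $d$ and all $2^{-d}\le\varepsilon<1$, Euclidean TSP has a randomized $(1+\varepsilon)$-approximation running in time $2^{C^dQ\,n^\eta}$ times a polynomial in the input length.*

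To prove Theorem 1, we keep the blocks and constraints of [CKO26] but allow the faults to destroy almost all wires. We place many copies of each variable and clause at random blocks and join them by random walks. Even if half of all steps are faulty, a set containing a $2^{-O(d/\log d)}$ fraction of the blocks stays well connected. With enough copies, every such set holds nearly the whole formula. Each block then carries $2^{O(d/\log d)}$ wires, and separating them geometrically costs only $O(d/\log d)$ further dimensions.

### 1.2 Further related work

Dinur and Meir [DM11] used routing to place a PCP on a prescribed graph, and Bafna, Minzer, Vyas and Yun [BMVY25] used fault-tolerant routing to do so without losing the gap. The latter network is an expander, in which most messages get through. Ours has sparse cuts.

Our analysis uses the Blakley–Roy inequality [BR65] and dependent random choice [FS11]. Copying variables so that every large part of an instance remains hard is related to Moshkovitz's fortification [Mos14]. The embedding in Section 4.2 is a local and exact version of Trevisan's [Tre00]; reusing labels at distant vertices is a familiar device for growth-restricted graphs [KL07]. The Steiner tree gadgets are Bartlmae's [Bar26]. The algorithm is a portal scheme in the style of [Aro98, Tal04].

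## 2 Preliminaries

Logarithms are binary and $\|\cdot\|$ is the Euclidean norm. The *size* of a 3-CNF formula is its number of clauses. *Bounded* means bounded by an absolute constant. In $k$-Means, $k$ is part of the input, and we partition the points into $k$ clusters so as to minimize the sum of squared distances to the centroids. Steiner points may lie anywhere in $\mathbb R^d$.

**Randomized Satisfiability Hypothesis** ([SH90]; see [MIT26]). *For no $\gamma<1$ does 3-SAT of size $N$ have a bounded-error randomized $2^{N^\gamma}$-time algorithm.*

The claimed refutations of ETH are consistent with this hypothesis. We use three standard results.

**Fact A** [Din07]. *There are $\delta_0>0$ and a polynomial-time map from 3-CNF formulas of size $N$ to 3-CNF formulas of size $N\,\mathrm{polylog}\,N$, with a bounded number of occurrences per variable, that preserves satisfiability. If the input is unsatisfiable, every assignment violates at least a $\delta_0$ fraction of the output clauses.*

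**Fact B** (assignment testers [DR06, BGHSV06, Din07]). *For every $\kappa>0$ there are $\rho>0$ and a polynomial-time map from a Boolean circuit to a 3-CNF formula over its input variables and new variables, with two properties. Every accepted input extends to a satisfying assignment. If an input differs from every accepted input in at least a $\kappa$ fraction of positions, then each of its extensions violates at least a $\rho$ fraction of the clauses.*

**Fact C** [PY91]. *In polynomial time one can replace each variable of a formula by one copy per occurrence, and add $O(1)$ two-literal clauses per copy, each joining two copies of one variable, so that occurrences are bounded. Satisfiability is preserved, and the minimum number of violated clauses does not decrease.*

**Parameters.** Throughout Sections 3–5.4, $d$ is large and $s$ is an integer with $1\le s\le2^{d^{1/3}}$. The final gap will be $\Omega(1/s)$. Put $\lambda=\log(ds)$ and
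$$t=\lceil\lambda\log d\rceil,\quad \ell=2\Big\lceil\frac d{\log d}\Big\rceil,\quad r=2\Big\lfloor\frac{\sqrt{d/t}}{2\log d}\Big\rfloor,\quad R=sr,\quad \nu=R^d,\quad \Delta=(dR)^t .$$
We call a quantity *small* if it is $2^{O(d/\log d)}$. Since $\log(dR)\le2\lambda=O(d^{1/3})$, the numbers $s$, $\Delta$ and $2^\ell$ are small. Moreover,
$$t\ell\ge d\ln(dR),\qquad tr^2\le\frac d{\log^2d},\qquad \Omega\Big(\frac{s\sqrt d}{\lambda^2}\Big)\le R\le s\sqrt d. \tag{1}$$
In particular $\log R=(1-o(1))\log(s\sqrt d)$.

We identify $\Gamma=\mathbb Z_R^d$ with the grid $\{0,\dots,R-1\}^d$. A graph is *local* if its vertices have *locations* in $\Gamma$ such that adjacent vertices are at squared distance $O(d/\log^2d)$ and each location holds a small number of vertices. A formula is local if its incidence graph is.

## 3 From 3-SAT to a Geometric CSP

We call the elements of $\Gamma$ *blocks*. A *step* is a sequence $g\in([d]\times\mathbb Z_R)^t$ of pairs $(i_j,z_j)$, and it leads from $x$ to $x+g:=x+\sum_jz_je_{i_j}$. There are $\Delta$ steps, and they lead exactly to the blocks that differ from $x$ in at most $t$ coordinates. A *move* is a pair $(x,g)$. A random walk takes independent uniform steps.

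A set $F\subseteq\Gamma\times\Gamma$ is *dense* if it is symmetric and contains $(x,x+g)$ for at least half of the moves. A walk *survives* $F$ if all its consecutive pairs lie in $F$. Given $F$, let
$$W_j(x,y)=\nu\cdot\Pr[\text{a random walk of length $j$ from $x$ survives $F$ and ends at $y$}].$$

**Lemma 4 (Surviving core).** *Let $F$ be dense, $0<\eta<1$, $\mu=2^{-\ell}$ and $\theta=\eta\mu^4/288$. There is $S\subseteq\Gamma$ with $|S|\ge\mu\nu/12$ such that $W_{2\ell}(x,y)\ge\theta$ for all but an $\eta$ fraction of the pairs $(x,y)\in S^2$.*

*Proof.* We first show $W_\ell\le3$. Let $U$ be the set of coordinates that the $\ell$ steps never select. Given $U$, the endpoint is uniform on the other coordinates, so it equals $y$ with probability at most $R^{|U|}/\nu$. By (1), a fixed set $I$ lies in $U$ with probability $(1-|I|/d)^{t\ell}\le(dR)^{-|I|}$. Hence
$$\mathbb E\,R^{|U|}=\sum_{I\subseteq[d]}(R-1)^{|I|}\Pr[I\subseteq U]\le(1+1/d)^d<3 .$$

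Next, let $A(x,y)=\Pr_g[x+g=y]$ for $(x,y)\in F$, and $A(x,y)=0$ otherwise. This matrix is symmetric and $W_j=\nu A^j$. Let $u$ be the unit vector with equal positive entries. As $\ell$ is even, Jensen's inequality applied to the spectral decomposition of $A$ gives
$$\mathbb E_{x,y}W_\ell(x,y)=u^{\mathsf T}A^\ell u\ge(u^{\mathsf T}Au)^\ell\ge\mu .$$

For $z\in\Gamma$ put $S_z=\{x:W_\ell(z,x)\ge\mu/2\}$ and $\sigma_z=|S_z|/\nu$. The two bounds above imply $\mathbb E_z\sigma_z\ge\alpha:=\mu/6$. Call $(x,y)$ *weak* if $\Pr_z[x,y\in S_z]<\eta\alpha^2/2$. A pair that is not weak satisfies
$$W_{2\ell}(x,y)=\mathbb E_z\,W_\ell(x,z)W_\ell(z,y)\ge\frac{\mu^2}4\cdot\frac{\eta\alpha^2}2=\theta .$$
Let $b_z\nu^2$ be the number of weak pairs in $S_z^2$. Then $\mathbb E_zb_z\le\eta\alpha^2/2$, so $\mathbb E_z[\sigma_z^2-b_z/\eta]\ge\alpha^2/2$. Some $z$ therefore has $\sigma_z\ge\alpha/2$ and $b_z\le\eta\sigma_z^2$. Take $S=S_z$. ∎

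### Embedding the incidence graph

A *wiring* of a formula consists of *clones* of its variables and clauses, each with a *home* block, and of *wires*. A wire is a walk from the home of a variable clone to the home of a clone of a clause containing that variable, and it is associated with these two clones. The *load* of a block is the number of clones homed there plus the number of wires visiting it.

**Theorem 5 (Robust wiring).** *Fix constants $c,\delta_0>0$. Let $\phi$ be a 3-CNF formula with $m$ clauses, where $d\nu\Delta\le m\le2d\nu\Delta$, in which each variable occurs at most $c$ times. There is a small number $L$ such that in randomized time $\mathrm{poly}(\nu)$ one can compute a wiring that, with probability at least $2/3$, has both of the following properties.*

1. *At most $\nu/8$ blocks have load greater than $L$.*
2. *For every dense $F$, one can select one clone of each variable and clause so that all but fewer than $\delta_0m$ clauses are* connected*. A clause is connected if its selected clone is joined to the selected clone of each of its variables by a wire that survives $F$.*

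*Proof.* Let $\eta=\delta_0/20$ and take $\mu,\theta$ from Lemma 4. Put $B=\lceil(12/\mu)\ln(1/\eta)\rceil$ and $K=\lceil\ln(1/\eta)/\theta\rceil$. Both are small.

Give every variable and clause $B$ clones with independent uniform homes. For each incidence of a variable and a clause, and each pair of their clones, launch $K\nu$ independent random walks of length $2\ell$ from the home of the variable clone. The walks that end at the home of the clause clone become wires. This takes time $\mathrm{poly}(\nu)$.

Each walk becomes a wire with probability $1/\nu$. The expected total load is thus at most $4mB+3mB^2K(2\ell+1)$, which is $\nu$ times a small number. Let $L$ be $80$ times that number. By Markov's inequality, property 1 holds with probability at least $9/10$.

For property 2, fix a dense $F$ and its set $S$ from Lemma 4. For each variable and clause, select the first clone with home in $S$, or any clone if there is none. Consider a single clause. It can fail to be connected in three ways.

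- The clause or one of its variables has no clone in $S$. This has probability at most $4(1-\mu/12)^B\le4\eta$. Otherwise, conditioned on which clones are selected, their homes are independent and uniform in $S$.
- One of the at most three pairs of homes has $W_{2\ell}<\theta$. This has probability at most $3\eta$.
- Some pair has $W_{2\ell}\ge\theta$, but none of its walks becomes a surviving wire. This has probability at most $3(1-\theta/\nu)^{K\nu}\le3\eta$.

So the expected number of unconnected clauses is at most $10\eta m=\delta_0m/2$.

This number is a function of at most $4m$ independent objects. Each variable contributes the homes of its clones. Each clause contributes the homes of its clones together with the step sequences of its walks. Changing one object changes the number by at most $c$. By McDiarmid's inequality [McD89], it reaches $\delta_0m$ with probability at most $\exp(-\delta_0^2m/(8c^2))$.

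Only pairs of the form $(x,x+g)$ matter, so there are at most $2^{\nu\Delta}$ sets $F$ to consider. Since $m\ge d\nu\Delta$, a union bound shows that property 2 fails with probability $o(1)$. ∎

### Constructing an instance of the CSP

Let $\phi_0$ be a 3-CNF formula of size at most $\nu$. Apply Fact A. The result has at most $\nu\,\mathrm{polylog}\,\nu\le d\nu\Delta$ clauses, so by taking disjoint copies we obtain a formula $\phi$ to which Theorem 5 applies.

Compute its wiring, and call a block *overloaded* if its load exceeds $L$. Delete all clones homed at overloaded blocks and all wires that visit one.

As in [CKO26], the CSP has one variable per block. The *label* of a block $x$ is a string of $3L$ bits. It contains one bit for each variable clone at $x$, an assignment to the variables of each clause clone at $x$, and one bit for each wire visiting $x$. The remaining bits are padding. A label is *valid* if

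- the assignment of each clause clone satisfies its clause, and
- each wire starting or ending at $x$ carries the value that the clone at that end gives to the wire's variable.

Let $C_{x,y}$ be the condition that the labels of $x$ and $y$ are valid and agree on every wire that visits both blocks. It is computed by a circuit of size $O(L)$. The CSP has one constraint $C_{x,x+g}$ for each move $(x,g)$.

### Exact equivalence and error analysis

**Lemma 6.** *If $\phi_0$ is satisfiable, so is the CSP. If $\phi_0$ is unsatisfiable and the wiring has both properties of Theorem 5, then every labeling violates more than a quarter of the constraints.*

*Proof.* A satisfying assignment of $\phi$, copied to all clones and wires, satisfies the CSP.

Conversely, suppose a labeling violates at most a quarter of the constraints. Let $F$ consist of the pairs $(x,y)$ such that $C_{x,y}$ holds and neither block is overloaded. This set is symmetric. It misses at most a $\frac14+\frac18+\frac18$ fraction of the moves, so it is dense.

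Select clones by property 2, and give each variable the bit of its selected clone, or any value if that clone was deleted. A wire that survives $F$ was not deleted, has valid labels at both ends, and carries the same bit throughout. Hence every connected clause is satisfied. Fewer than $\delta_0m$ clauses of $\phi$ are violated, so $\phi_0$ is satisfiable. ∎

## 4 Local Formulas and Their Geometry

### 4.1 From the geometric CSP to local 3-SAT

**Theorem 7.** *There are $\delta>0$ and a randomized $\mathrm{poly}(\nu)$-time algorithm that maps each 3-CNF formula $\phi_0$ of size at most $\nu$ to a local 3-CNF formula $\psi$, with bounded occurrences and $m\ge\nu$ clauses, such that*

1. *if $\phi_0$ is satisfiable, so is $\psi$, and*
2. *otherwise, with probability at least $2/3$, every assignment violates at least $\delta m/s$ clauses of $\psi$.*

*Proof.* We transform the CSP in three stages, each of which preserves satisfiability.

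**Boolean variables.** Encode labels with a binary linear code of length $L'=O(L)$ and constant relative distance $\kappa$ [Jus72]. Create $L'$ Boolean variables at each block. For a move $(x,g)$, consider the circuit that accepts two words if they encode labels satisfying $C_{x,x+g}$. Apply Fact B with parameter $\kappa/4$, and substitute the variables of $x$ and $x+g$ for the inputs. Locate the new variables and clauses at $x$. Repeat clauses so that every move has between $q$ and $2q$ of them, where $q=\mathrm{poly}(L)$ is small.

Given a Boolean assignment, decode each block to a nearest codeword. Suppose the decoded labels violate $C_{x,x+g}$. Then every accepted pair differs from the decoded pair in one of the two words, so it is at distance at least $\kappa L'/2$ from the assigned pair. Therefore a $\rho$ fraction of the clauses of this move is violated. In case 2, Lemma 6 shows that at least a $\rho/8$ fraction of all clauses is violated.

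**Bounded occurrences.** Apply Fact C, and locate all copies of a variable, and the clauses joining them, at the location of that variable. The gap remains constant. Each block is involved in at most $2\Delta$ moves, so each location holds a small number of variables and clauses. The locations of a clause and any of its variables differ in at most $t$ coordinates.

**Short edges.** Consider an occurrence of a variable $v_0$, located at $x$, in a clause located at $y$. For $i=1,\dots,s$, place a new variable $v_i$ and two clauses expressing $v_{i-1}\leftrightarrow v_i$ at $\lfloor x+\frac is(y-x)\rfloor$, rounded coordinatewise. Replace the occurrence by $v_s$.

The number of clauses grows by a factor of at most $7s$, and the minimum number of violated clauses does not decrease. Consecutive locations differ in at most $t$ coordinates, by at most $r$ in each. By (1), their squared distance is at most $d/\log^2d$.

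Finally, a chain that visits a location $z$ belongs to a clause whose location differs from $z$ in at most $t$ coordinates. There are at most $\Delta$ such locations, so $z$ still holds a small number of objects. ∎

### 4.2 From local graphs to point sets

**Lemma 8.** *Let $H$ be a simple local graph of maximum degree at most a constant $b$. In time $\mathrm{poly}(\nu)$ one can map its vertices to integer points in dimension $d+O(d/\log d)$ so that, for some $a>0$, adjacent vertices are at distance exactly $a$ and all other pairs are at squared distance at least $(1+\frac1{2b})a^2$.*

*Proof.* Let the integer $h=O(d/\log^2d)$, $h\ge1$, bound the squared edge lengths. Let the small number $M$ bound the number of vertices per location. Choose the least positive even integer $\Lambda$ such that $w:=8b\Lambda^2h$ satisfies
$$2^w>2bM(2d+1)^{16b^2h}.$$
Then $w=O(d/\log d)$.

Give each vertex $b$ *ports*: its incident edges, which it shares with its neighbors, and private ports for the rest. We color the ports greedily in two ways.

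- Each port gets one of $2b^2$ *slots*. Distinct ports at equal or adjacent vertices get different slots.
- Each port gets one of $2^w$ *names*. Distinct ports get different names if they belong to vertices whose locations are at squared distance at most $16b^2h$.

The names suffice, because an integer vector of squared norm at most $j$ is a sum of $j$ vectors from $\{0,\pm e_i\}$.

Identify the names with words of length $w$ over an alphabet of size $p=4^{8b}$, any two agreeing in at most $w/(8b)$ positions. A greedy choice finds them in time $2^{O(w)}$, as each word excludes at most $2^wp^{w-w/(8b)}=p^w/2^w$ words.

A vertex uses the name of each of its ports as its word for that port, with one exception. For an edge $e=uv$, one endpoint changes the first
$$m_e=\tfrac12\Lambda^2\big(h-\|\mathrm{loc}(u)-\mathrm{loc}(v)\|^2\big)\le\frac w{16b}$$
symbols. Write each word in $\{0,1\}^{pw}$ by replacing each symbol with its indicator vector. The point of $v$ consists of $\Lambda\,\mathrm{loc}(v)$, followed by one section per slot. A section holds the word of $v$ for its port in that slot, or zeros if there is no such port.

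For an edge $e=uv$, the slot of $e$ contributes $2m_e$ to the squared distance. The other $2(b-1)$ ports lie in distinct slots and contribute $w$ each. Together with the locations, the total is
$$a^2=\Lambda^2h+2(b-1)w\le(2b-\tfrac{15}8)w .$$

Now let $u,v$ be distinct and non-adjacent. If their locations have squared distance more than $16b^2h$, the first $d$ coordinates already contribute $2bw$. Otherwise their ports have different names, so a word of $u$ and a word of $v$ agree in at most $w/(4b)$ positions. The squared distance is then at least $2bw-2b\cdot w/(4b)=(2b-\frac12)w$. In both cases it is at least $(1+\frac1{2b})a^2$. ∎

## 5 Hardness of Approximation via Local Formulas

Let $\psi$ be the formula of Theorem 7, with $m$ clauses and without unused variables. Call it *far* if every assignment violates at least $\delta m/s$ clauses.

We say that a problem *inherits the gap* if from $\psi$ we can compute, in time $\mathrm{poly}(\nu)$, a threshold and an instance with the following properties. The instance has between $\nu$ and $\nu\,2^{O(d/\log d)}$ points, in dimension $d+O(d/\log d)$. The threshold is met if $\psi$ is satisfiable, and it is missed by a factor $1+\Omega(1/s)$ if $\psi$ is far.

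### 5.1 Euclidean TSP

**Theorem 9.** *Euclidean TSP inherits the gap.*

*Proof.* **Construction.** We arrange the textbook reduction to Hamiltonian cycle [Sip12] so that it is local. Add an unused variable at every location. Since $R$ is even, the grid has a Hamiltonian cycle, and we order the variables cyclically along it. Consecutive variables are at distance at most $1$.

A variable with $j$ occurrences becomes a *row*
$$u,\ \sigma_0,\ \alpha_1,\ \beta_1,\ \sigma_1,\ \dots,\ \alpha_j,\ \beta_j,\ \sigma_j,\ u',$$
with arcs in both directions between consecutive vertices. Both ends of each row have arcs to both ends of the next row. Each clause $C$ becomes one vertex. If the $i$-th occurrence lies in $C$, add the arcs $\alpha_i\to C\to\beta_i$ when it is positive, and $\beta_i\to C\to\alpha_i$ when it is negative.

Replace each vertex $v$ by a path $v^{\rm in}v^{\rm mid}v^{\rm out}$, and each arc $v\to v'$ by the edge $v^{\rm out}v'^{\,\rm in}$. With the inherited locations, this gives a local graph $H$ of maximum degree $4$ on $n=\Theta(m)$ vertices. Embed it by Lemma 8 and take the threshold $an$.

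**Exact Equivalence.** Suppose $\psi$ is satisfiable. Traverse the rows of true variables rightwards and the others leftwards, and visit each clause by a detour from one true occurrence. This is a Hamiltonian cycle of $H$, so it has length $an$.

**Error Analysis.** Consider a tour with $J$ steps that are not edges of $H$. Its length is $a(n+\Omega(J))$. Call a vertex of the digraph *intact* if none of its three copies is incident to such a step. At most $2J$ vertices are not intact.

Call an arc *used* if its edge is on the tour. An intact vertex has exactly one used incoming arc and one used outgoing arc. No two intact vertices form a used 2-cycle, as that would be a 6-cycle inside the tour.

Take a row whose vertices are all intact. Each $\sigma_i$ is passed either rightwards or leftwards. We claim that $\sigma_{i-1}$ and $\sigma_i$ have the same direction.

- Suppose $\sigma_{i-1}\to\alpha_i$ and $\sigma_i\to\beta_i$ are used. Then neither $\alpha_i$ nor $\beta_i$ can leave along the row. But only one of them has an arc to a clause.
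- Suppose $\alpha_i\to\sigma_{i-1}$ and $\beta_i\to\sigma_i$ are used. Then neither can be entered along the row. But only one of them has an arc from a clause.

This proves the claim. Make the variable true if the common direction is rightwards, and false otherwise.

Now take an intact clause vertex whose variables have intact rows. If it is entered from some $\alpha_i$, then the occurrence is positive and $\alpha_i\to\sigma_{i-1}$ is unused, so the variable is true. If it is entered from some $\beta_i$, the occurrence is negative and the variable is false. Hence only $O(J)$ clauses are violated. If $\psi$ is far, then $J=\Omega(n/s)$. ∎

### 5.2 Maximum Independent Set

**Theorem 10.** *Maximum Independent Set of unit balls inherits the gap.*

*Proof.* Let $H$ have one vertex per literal occurrence, located at its clause. Join two occurrences if they lie in the same clause or are complementary. This graph is local and has bounded degree. Its independence number $\alpha(H)$ is the maximum number of simultaneously satisfiable clauses. Embed it by Lemma 8. Equal balls of diameter slightly greater than $a$ around the points have intersection graph $H$. Rescale, and take the threshold $m$. ∎

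### 5.3 Euclidean $k$-Means

**Theorem 11.** *Euclidean $k$-Means inherits the gap.*

*Proof.* **Construction.** Replace each literal occurrence $l$ by a fresh variable $y$, and add the clause $\neg y\vee l$ at the same location. This preserves satisfiability, locality and, up to a constant factor, the gap. Afterwards any two clauses share at most one variable.

Let $H$ have the variables and clauses as vertices. Join each variable to the clauses containing it, and join two clauses if they share a literal. The graph is local, has bounded degree $b$, and has $n=\Theta(m)$ vertices. Embed it by Lemma 8. Let $k$ be the number of variables and take the threshold $a^2(n-k)/2$.

**Exact Equivalence.** The cost of a cluster $X$ is $|X|^{-1}\sum_{\{x,y\}\subseteq X}\|x-y\|^2$. For a clique this equals $a^2(|X|-1)/2$. A satisfying assignment gives a partition into $k$ cliques: put each clause with the variable of one of its true literals. This meets the threshold.

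**Error Analysis.** We may assume that there are exactly $k$ nonempty clusters. Since degrees are bounded, a cluster $X$ that is not a clique has $\Omega(|X|^2)$ non-adjacent pairs. It therefore costs $a^2(|X|-1)/2+\Omega(a^2|X|)$. If $J$ points lie in such clusters, the total exceeds the threshold by $\Omega(a^2J)$.

A clique contains at most one variable, and at least $k-J$ clusters are cliques containing one. So at most $J$ clusters are cliques without a variable, and these hold at most $(b+1)J$ points.

In a clique containing a variable $v$, any two clauses share a literal, which must be a literal of $v$. One value of $v$ therefore satisfies all of them. These values violate at most $(b+2)J$ clauses in total. If $\psi$ is far, then $J=\Omega(n/s)$. ∎

### 5.4 Euclidean Steiner Tree

We use Bartlmae's densely sampled *cables*, his square gadget, and his fallback connections of length $4/3$ [Bar26]. The layout is different, so we give a full analysis. In a square of side $\sqrt2$, the Steiner tree of three corners has length $1+\sqrt3>8/3$. That of all four corners has length $\sqrt2+\sqrt6=4-\xi$, where $\xi>0$.

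**Theorem 12.** *Euclidean Steiner Tree inherits the gap.*

*Proof.* **Construction.** Start from the graph $H$ of Theorem 10. Replace each vertex of degree $j\ge1$ by a path on $2j-1$ vertices, attaching its edges at the odd positions. This raises the independence number by $j-1$. Then subdivide every edge twice, which raises it by one per edge.

The resulting graph $H'$ is local, and $\alpha(H')-\alpha(H)$ is known. It has a proper edge coloring with colors $1,2,3$: color the edges at the old vertices first and the middle edges last. Add half-edges so that each vertex sees all three colors. Call the vertices *gadgets*, and call the edges and half-edges *elements*. Let $U$ be the set of elements.

Form a graph $G$ on the gadgets, one *hub* per element, and one extra vertex per location. Join each hub to the gadgets of its element and locate it at one of them. Add a Hamiltonian path that lists all vertices in their order along a Hamiltonian cycle of the grid. Then $G$ is local, has bounded degree, and has $\Theta(m)$ vertices. Embed it by Lemma 8, scale so that $1000\le a\le2000$, and draw its edges as segments.

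All vertices are at distance at least $a$, so incident edges meet at an angle of at least $60^\circ$. For points on two non-incident edges, the squared distance is a convex combination of the four squared distances between their endpoints, minus at most $a^2/4$ for each edge. It is thus at least $a^2/2$. Consequently:

> (∗) Two points on distinct edges that are within distance $102$ of each other both lie within distance $120$ of a common endpoint of these edges.

Add two dimensions, containing a square of side $\sqrt2$ with corners $z_0,\dots,z_3$. We define one cable for the Hamiltonian path and one for each element.

- The *backbone* is the Hamiltonian path times $\{z_0\}$.
- The cable of an element of color $i$ consists of the edges from its hub to its gadgets, times $\{z_i\}$. At the hub it has one more segment, which runs from $z_i$ towards $z_0$ and stops at distance $4/3$ from $z_0$.

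Each cable is a tree. By (∗), distinct cables are at least $4/3$ apart. Let $\mathcal L=\Theta(m)$ be their total length.

Let $\tau=c'/s$ for a sufficiently small constant $c'>0$. The terminals are the endpoints of all segments, and points along the segments at spacing at most $\tau^2$. There are $O(ms^2)$ of them. Put
$$X=\mathcal L+\tfrac43|U|-\xi\,\alpha(H').$$
We show that $X-O(\tau m)\le\mathrm{OPT}\le X$. Since $X=\Theta(m)$, and $\alpha(H')$ drops by $\delta m/s$ when $\psi$ is far, this proves the theorem. The threshold is the value that $X$ takes when $\alpha(H)=m$.

**Upper bound.** Take all cables. At each gadget of a maximum independent set, add the Steiner tree of the square. Join each remaining element to the backbone by a segment of length $4/3$ at its hub. The total length is $X$.

**Error Analysis.** Let $T$ be an optimal tree, of length $|T|\le X$. The *tube* of a cable is its closed $\tau$-neighborhood. The tubes are disjoint.

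*Inside the tubes.* A component of $T$ inside a tube that contains a terminal must reach the boundary of the tube, so it has length at least $\tau$. There are thus at most $|T|/\tau$ such components. By adding cable pieces of total length at most $\tau|T|$, we connect the terminals of each cable within its tube.

Consider a disc of radius $\tau$ perpendicular to a cable segment and centered on it, at distance at least $3\tau$ from both ends. By the bounds on angles and distances, it avoids the $\tau$-neighborhoods of all other segments. As the cable is a tree, the disc separates the two ends of the segment within the tube. So the connected set meets every such disc.

The discs of different segments sweep disjoint cylinders. Projecting each cylinder onto its axis shows that $T$ has length at least $\mathcal L-O(\tau m)$ inside the tubes.

*Outside the tubes.* Consider a connected polygonal set of length at most $100$ that meets $j\ge2$ tubes. If it meets the tubes of two or more elements, then by (∗) these elements all belong to one gadget, and it meets them away from their hubs. Hence $j\le4$. Using the distance between cables for $j=2$, and projecting onto the plane of the square for $j=3,4$, its length is at least
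$$\tfrac43-2\tau\quad(j=2),\qquad \tfrac83-3\tau\quad(j=3),\qquad 4-\xi-4\tau\quad(j=4).$$
When $j=4$ we call the set *full*. A full set meets the backbone and the three elements of a gadget.

A tree of length $y>100$ is covered by a closed walk of length $2y$, and so by at most $y/25$ connected sets of length at most $100$. If it meets $j$ tubes, then $j\le4y/25$, and in particular $y\ge\frac43(j-1)$.

The components of the closure of the part of $T$ outside the tubes link all $|U|+1$ tubes together. Add them one at a time. Begin with a maximal family of full components whose gadgets pairwise share no element. There are at most $\alpha(H')$ of these, and each reduces the number of linked classes by three.

Any later component that reduces this number by $i\ge1$ has length at least $\frac43i-4\tau$. For a full component this holds because maximality gives $i\le2$. The reductions sum to $|U|$, so the length outside the tubes is at least $\frac43|U|-\xi\alpha(H')-4\tau|U|$. Adding the two parts gives $|T|\ge X-O(\tau m)$. ∎

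### 5.5 Running time

*Proof of Theorem 1.* Apply Theorems 7 and 9–12 with grid dimension $d'=d-\lceil Cd/\log d\rceil$ and $s=\lfloor c/\varepsilon\rfloor$, and let $\varepsilon_0=c$. For a large constant $C$, the instances fit into $\mathbb R^d$. For a small constant $c\le1/2$, the gap exceeds $1+2\varepsilon$, which leaves room to round coordinates and thresholds to $O(\log Q)$ bits.

By (1), $\nu=R^{d'}$ satisfies $Q^{1-o(1)}\le\nu\le2^{-d}Q$. Hence $\nu\le n\le\nu\,2^{O(d/\log d)}\le Q$. ∎

*Proof of Corollary 2.* Let $\varepsilon=\varepsilon_0d^{-\beta}$, with $\beta=0$ for parts 1 and 2. Given a formula of size $N$, choose the least admissible $d$ with $\nu\ge N$. Increasing $d$ by one changes $\log Q$ by a factor $1+o(1)$, so both $Q$ and $n$ are $N^{1+o(1)}$.

For $\beta=0$ we have $\log Q=(\frac12+o(1))d\log d$, which gives part 1. An $n^{d^{cd}}$-time algorithm would decide 3-SAT in time $2^{N^{2c+o(1)}}$, so any $c<\gamma/2$ works in part 2. For the second claim of part 2, repeat all points equally often until there are $n'=2^{\Theta(N^{\gamma/2})}$ of them. The gap is unchanged, and $d=O(\log\log n'/\log\log\log n')$. Finally, an algorithm as in part 3 would decide 3-SAT in time $2^{N^{1-\eta/2+o(1)}}$. ∎

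## 6 A Matching Approximation Scheme for TSP

We use the following theorem of Charikar, Chekuri, Goel, Guha and Plotkin [CCGGP98]. For finite $X\subset\mathbb R^d$ and $D>0$, one can sample in polynomial time a partition of $X$ into clusters of diameter at most $D$ that separates any $x,y$ with probability $O(\sqrt d)\,\|x-y\|/D$.

*Proof of Theorem 3.* Let $j=\lceil2/\eta\rceil$ and $\beta=\varepsilon/(C_1j\sqrt d)$ for a large constant $C_1$. Let $D$ be the diameter of the input. Keep a maximal subset with pairwise distances at least $\varepsilon D/(8n)$. Reinserting the other points at the end costs at most $\varepsilon\,\mathrm{OPT}/4$.

**Construction.** We build a graph recursively. On a set $X$ with $|X|\le n^{1/j}$, take all edges. Otherwise put $K=\lceil|X|/n^{1/j}\rceil\ge2$. Let $\rho(x)$ be the least radius of a closed ball around $x$ that contains $K$ points of $X$. This function is 1-Lipschitz.

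Choose $\vartheta\in[0,1)$ uniformly and put $\sigma_i=2^{i+\vartheta}$. Let *class $i$* consist of the points with $\sigma_i\le\rho(x)<2\sigma_i$. There are $O(\log(n/\varepsilon))$ nonempty classes. In class $i$, sample a partition with diameter bound $\sigma_i/2$, and choose a maximal $\beta\sigma_i$-separated set of *portals*. Join every portal to all of $X$, and recurse on each cluster with its portals removed.

Compute a shortest closed walk through all vertices of the resulting graph, and shortcut it.

**Running Time.** Each cluster has fewer than $K$ points, so the recursion has at most $j$ levels. A portal of class $i$ has at least $K$ points of $X$ within distance $2\sigma_i$. By comparing volumes, each point is that close to at most $(5/\beta)^d$ portals of the class. So each class has at most $(5/\beta)^dn^{1/j}$ portals.

For each call, form a bag from its portals and those of its ancestors, adding all of $X$ in a base call. This is a tree decomposition of width
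$$w=O\big(j\,(5/\beta)^dn^{1/j}\log(n/\varepsilon)\big).$$
An optimal closed walk uses each edge at most twice. The standard dynamic program, which stores degree parities and the partition of a bag into components, finds it in time $2^{O(w\log w)}$ times a polynomial. For $\varepsilon\ge2^{-d}$ we have $w\log w\le C^dQn^\eta$, with $C$ depending only on $\eta$.

**Error Analysis.** Follow an edge $xy$ of an optimal tour of the kept points down the recursion. It is present in the graph unless some call separates its endpoints. Consider a call containing both, with $\rho(x)\le\rho(y)$.

The endpoints fall in different classes with probability at most $\log(\rho(y)/\rho(x))\le2\|x-y\|/\rho(x)$. They fall in different clusters of one class with probability $O(\sqrt d)\,\|x-y\|/\rho(x)$. In either case, reroute the edge through a portal within distance $\beta\rho(x)$ of $x$. This costs at most $2\beta\rho(x)$ extra.

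Over all levels, the expected extra cost is $O(j\beta\sqrt d)\|x-y\|$, which is at most $\varepsilon\|x-y\|/12$ for large $C_1$. By Markov's inequality, with probability at least $2/3$ the graph contains a spanning closed walk of length at most $(1+\varepsilon/4)\mathrm{OPT}$. ∎
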